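\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand\Z{{\mathbb Z}}
\newcommand\R{{\mathbb R}}
\newcommand\PP{{\mathbb P}}
\newcommand\E{{\mathbb E}}
\newcommand\eu{{\rm e}}

\begin{document}

\begin{center}
\textbf{\LARGE The moment condition for greedy lattice animals\\}
\medskip
\textbf{\LARGE and directed last passage percolation}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip 8mm

\begin{abstract}
Place independent copies of a non-negative random variable $X$ on $\Z^d$, $d \geq 2$.
We prove that greedy lattice animals, greedy lattice paths and directed last passage times
grow linearly if and only if
$$
\int_0^\infty t^{\frac{d-1}{d+1}} \, \PP(X>t)^{\frac{2}{d+1}} \, dt \, < \, \infty .
$$
This closes the gap left by the work of J.~T.~Cox, A.~Gandolfi, P.~Griffin and H.~Kesten and of
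J.~Martin. The expected weights are determined, for every law and every size, up to factors
depending only on $d$. For the critical tail $t^{-d}$, the almost sure order of growth is
$n (\log n)^{(d+1)/2d}$. The same integral decides whether first passage percolation on the
Boolean model can have a positive time constant. The proofs combine superadditivity, an
exponential tail inequality and blocks along geometric scales.
\end{abstract}

\vskip 4mm

\section{Introduction and main results}

Fix $d \geq 2$, and let ${(X_v)}_{v \in \Z^d}$ be independent copies of a non-negative random
variable $X$. The weight of a finite set of sites is the sum of the $X_v$ over this set, and an
animal is a finite connected subset of $\Z^d$. For $n \geq 1$, denote by $N(n)$ the largest weight
of an animal of $n$ sites containing the origin, and by $M(n)$ the largest weight of a self-avoiding
path of $n$ sites issued from the origin. Denote by $H(n)$ the largest weight of a directed path
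(one whose steps are coordinate vectors) from $0$ to $(n, \ldots, n)$, the origin not being counted.
The sequences $H$ and $N$ are non-decreasing and, with $H(0) = 0$,
\begin{equation} \label{eq.order}
H \big( \lfloor (n-1)/d \rfloor \big) \, \leq \, M(n) \, \leq \, N(n).
\end{equation}

The first question about these models is for which laws they grow linearly in $n$.
J.~T.~Cox, A.~Gandolfi, P.~Griffin and H.~Kesten \cite{CGGK93} showed that $\E X^d < \infty$ is
necessary, and that $\E X^d (\log^+ X)^{d+\varepsilon} < \infty$ for some $\varepsilon > 0$ is sufficient.
Under the latter condition, A.~Gandolfi and H.~Kesten \cite{GK94} proved that $N(n)/n$ and
$M(n)/n$ converge almost surely to constants. J.~Martin \cite{M02,M04} weakened the sufficient
condition to
\begin{equation} \label{eq.martin}
\int_0^\infty \PP(X > t)^{1/d} \, dt \, < \, \infty
\end{equation}
and raised the problem of the exact condition (cf.~\cite{M06}).

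More recently, S.~Ganguly, V.~Ginsburg and K.~Nam \cite{GGN24} discovered that a finite second
moment does not ensure linear growth of $H(n)$ in the plane. For the planar tail $t^{-2}$, they
placed the growth between $n (\log n)^{3/4}$, up to an iterated logarithm, and $n \log n$, with
analogues in higher dimensions. We are not aware of any earlier condition which is both necessary
and sufficient, or of any improvement of the sufficient condition \eqref{eq.martin}.

The answer is given by a Lorentz norm, strictly between the two classical conditions. Set
$$
q \, = \, \frac{2d}{d+1} \, , \qquad
{\|X\|}_* \, = \, \bigg( \int_0^\infty t^{q-1} \, \PP(X>t)^{q/d} \, dt \bigg)^{1/q} .
$$
Note that $1 < q < d$. Unless otherwise stated, $c$ and $C$ are positive constants which depend only
on $d$ and may change from line to line, and $a \asymp b$ means $cb \leq a \leq Cb$.
The $L^p$-norm is written ${\|\cdot\|}_p$.

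\begin{theorem} \label{thm.linear}
Let $F$ be any one of $H$, $M$, $N$. If ${\|X\|}_* < \infty$, then $F(n)/n$ converges, almost surely
and in $L^q$, to a constant $f \asymp {\|X\|}_*$, and
\begin{equation} \label{eq.maximal}
\Big\| \sup_{n \geq 1} \frac{F(n)}{n} \Big\|_q \, \leq \, C \, {\|X\|}_* .
\end{equation}
If ${\|X\|}_* = \infty$, then $F(n)/n \to \infty$ almost surely.
\end{theorem}

For instance, let $\PP(X>t)$ be of order $t^{-d} (\log t)^{-\theta}$ at infinity. The $d$-th moment
is finite when $\theta > 1$, and \eqref{eq.martin} holds when $\theta > d$. By
Theorem~\ref{thm.linear}, the growth is linear exactly when $\theta > \frac{d+1}{2}$.

The theorem has a non-asymptotic form which requires no assumption on the law. Introduce the quantiles
$$
t_k \, = \, \inf \big\{ t \geq 0 \, ; \, \PP(X>t) \leq 2^{-dk} \big\}, \qquad k \geq 0,
$$
so that $t_0 = 0$, and put
$$
a_k \, = \, 2^{-k} t_k, \qquad
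A_K \, = \, \bigg( \sum_{k=1}^K a_k^q \bigg)^{1/q}, \qquad
\Lambda_n \, = \, A_{\lceil \log_2 n \rceil} .
$$
Let $m_n$ be the expected maximum of $n^d$ independent copies of $X$.

\begin{theorem} \label{thm.mean}
For every law of $X$ and every $n \geq 1$,
$$
\E H(n) \, \asymp \, \E M(n) \, \asymp \, \E N(n) \, \asymp \, n \Lambda_n + m_n .
$$
\end{theorem}

In the range between linear growth and the heavy tails studied in \cite{HM07}, the first term also
gives the almost sure behaviour.

\begin{theorem} \label{thm.as}
Assume that $\sup_{t>0} t^d \, \PP(X>t) < \infty$ and ${\|X\|}_* = \infty$. Then, for $F = H, M, N$,
almost surely,
$$
c \, \leq \, \liminf_{n \to \infty} \frac{F(n)}{n \Lambda_n}
\, \leq \, \limsup_{n \to \infty} \frac{F(n)}{n \Lambda_n} \, \leq \, C .
$$
\end{theorem}

In the preceding example, the order of growth is therefore $n (\log n)^{(d+1-2\theta)/2d}$ for
$0 \leq \theta < \frac{d+1}{2}$, and $n (\log \log n)^{(d+1)/2d}$ for $\theta = \frac{d+1}{2}$. The
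case $\theta = 0$ closes the gap in \cite{GGN24} mentioned above. We do not determine whether the
ratios in Theorem~\ref{thm.as} converge.

Condition \eqref{eq.martin} enters other models through greedy animals. We treat one of them.
Let $\Sigma$ be the union of closed balls in $\R^d$ whose centres form a Poisson process of intensity
$\lambda > 0$ and whose radii are independent copies of a positive random variable $R$. The travel time
of a polygonal path is its length outside $\Sigma$, and $T(x,y)$ is the infimum of the travel times
from $x$ to $y$. By Kingman's theorem and isotropy, $T(0,x)/|x|$ converges in $L^1$, as
$|x| \to \infty$, to a constant $\mu$. Let $\pi(r)$ be the probability that a polygonal path inside
$\Sigma$ joins the spheres of radii $r$ and $2r$ centred at the origin.
J.-B.~Gou\'er\'e and M.~Th\'eret \cite{GT17} proved that, if $R$ satisfies \eqref{eq.martin}, then
$\mu > 0$ exactly in the strongly subcritical phase, where $\pi(r) \to 0$. The following statement
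covers all laws.

\begin{theorem} \label{thm.boolean}
The time constant $\mu$ is positive if and only if ${\|R\|}_* < \infty$ and $\pi(r) \to 0$ as
$r \to \infty$.
\end{theorem}

When $\E R^d < \infty$, it is known that $\pi(r) \to 0$ for small $\lambda$ (\cite{G08}, see also
\cite{GT17}). Hence there are strongly subcritical Boolean models whose time constant vanishes.

The block argument for Theorem~\ref{thm.as} is modelled on that of M.~Ledoux's law of the iterated logarithm for last passage
percolation \cite{L18}. In both papers, upper bounds come from a non-asymptotic exponential tail inequality applied
along a geometric sequence, and lower bounds from pointwise superadditivity over independent blocks.
In \cite{L18} the tail inequalities are supplied by exact solvability. Here one has to be proved
(Lemma~\ref{lem.tail}), and the blocks have to be used at all geometric scales within a single path
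(Lemma~\ref{lem.lower}).

The exponent $q$ may be understood heuristically. Sites of weight $t_k$ are at distance about $2^k$
from each other. A path which bends by angles $w_k$ to visit them collects $a_k w_k^{(d-1)/d}$ per unit
length, and becomes longer by a proportion $w_k^2$. The maximum of $\sum_k a_k w_k^{(d-1)/d}$ under
the constraint $\sum_k w_k^2 \leq 1$ is the $\ell^q$-norm of $(a_k)$, whereas \eqref{eq.martin}
corresponds to the $\ell^1$-norm.

This balance is not new. It is behind the factor $(\log n)^{3/4}$ in the matching theorem of
T.~Leighton and P.~Shor \cite{LS89}, and it appears in \cite{DW23,OPW25}. The multi-scale construction
of a heavy path in \cite{GGN24} is the closest precedent of Lemma~\ref{lem.lower}. The summation over
scales of the quadratic costs of detours goes back to P.~Jones' travelling salesman theorem
\cite{J90}. The main new point is the upper bound, in which the sites are inserted into a polygon by
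decreasing weight, so that the increments of length telescope.

Apart from textbook facts, the proofs use only one earlier result: for bounded non-negative weights,
$N(n)/n$ and $M(n)/n$ converge almost surely to constants \cite{GK94}.

\section{Proofs}

We begin with a few tools. The definition of the quantiles gives
\begin{equation} \label{eq.quantile}
\PP(X > t_k) \, \leq \, 2^{-dk}, \qquad \PP(X>t) \, > \, 2^{-dk} \quad \text{for } 0 \leq t < t_k .
\end{equation}
Splitting the integral along the intervals $[t_{k-1}, t_k)$, we get
\begin{equation} \label{eq.norm}
{\|X\|}_*^q \, \asymp \, \sum_{k \geq 1} (t_k^q - t_{k-1}^q) \, 2^{-qk} \, \asymp \, \sum_{k \geq 1} a_k^q .
\end{equation}
Since $1 - (1-p)^n \asymp \min(1, np)$, we also have
\begin{equation} \label{eq.max}
m_{2^K} \, \asymp \, \int_0^\infty \min \big( 1, 2^{dK} \, \PP(X>t) \big) \, dt
\, = \, t_K + 2^{dK} \int_{t_K}^\infty \PP(X>t) \, dt .
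\end{equation}
Concatenation of directed paths yields the superadditivity inequality
\begin{equation} \label{eq.super}
H(n) \, \geq \, \sum_{j=1}^{\lfloor n/r \rfloor} H_j(r), \qquad n, r \geq 1,
\end{equation}
where $H_j(r)$ is the passage time from $(j-1)(r, \ldots, r)$ to $j(r, \ldots, r)$, the initial site
not being counted. For fixed $r$, the $H_j(r)$ are independent copies of $H(r)$.

The tail inequality requires some notation. Fix $K \geq 1$. The rank of a site $v$ is the largest
$j \in \{1, \ldots, K\}$ such that $X_v > t_{j-1}$, and is $0$ if $X_v = 0$. A site has rank
$j \geq 1$ with probability at most $2^{-d(j-1)}$. A tour is a finite, possibly empty, sequence
$\Gamma = (v_1, \ldots, v_m)$ of distinct non-zero sites, viewed as the closed polygon
$0, v_1, \ldots, v_m, 0$. Let $\Gamma_j$ be the tour obtained by keeping only the sites of rank at
least $j$. Write $n_j$ for its number of sites and $\ell_j$ for its Euclidean length. By the triangle
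inequality,
$$
\ell_1 \, \geq \, \ell_2 \, \geq \, \cdots \, \geq \, \ell_{K+1} \, = \, 0 .
$$

\begin{lemma} \label{lem.tail}
There is $c_0 = c_0(d) > 0$ with the following property. Let $1 \leq k \leq K$, and let
$\alpha_j \in (0,1]$ and $\beta_j > 0$, $k \leq j \leq K$, satisfy
\begin{equation} \label{eq.condition}
\sum_{j=k}^K 2^{-dj} \, \alpha_j^{-(d-1)/2} \, \beta_j^{-(d+1)/2} \, \leq \, c_0 .
\end{equation}
Then there is a random variable $Y \geq 0$ with $\E \, \eu^Y \leq 2$ such that, for all tours simultaneously,
$$
n_k \, \leq \, \sum_{j=k}^K \big[ \alpha_j (\ell_j - \ell_{j+1}) + \beta_j \ell_j \big] + Y .
$$
\end{lemma}

\begin{proof}
We first check that for $0 < \alpha \leq 1$, $\beta > 0$ and any unit vector $u$,
\begin{equation} \label{eq.sum}
\sum_{z \in \Z^d \setminus \{0\}} \eu^{ - \alpha (|z| - z \cdot u) - \beta |z| }
\, \leq \, C_1 \, \alpha^{-(d-1)/2} \, \beta^{-(d+1)/2},
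\end{equation}
where $C_1 = C_1(d)$. If $\beta > 1$, the sum is at most $C \eu^{-\beta}$, which is enough. If
$\beta \leq 1$, the exponent is $3$-Lipschitz in $z$, so the sum is at most $C$ times the
corresponding integral. For $z = r \omega$ with $|\omega| = 1$, we have
$|z| - z \cdot u = r |\omega - u|^2/2$. The integral over $\omega$ of
$\eu^{-\alpha r |\omega - u|^2/2}$ is at most $C (\alpha r)^{-(d-1)/2}$, and integration against
$r^{d-1} \eu^{-\beta r} dr$ gives \eqref{eq.sum}.

Now set
$$
Z \, = \, \sum_\Gamma \exp \bigg( n_k - \sum_{j=k}^K \big[ \alpha_j (\ell_j - \ell_{j+1}) + \beta_j \ell_j \big] \bigg),
$$
the sum running over the tours all of whose sites have rank at least $k$. The empty tour shows that
$Z \geq 1$. The quantities in the statement depend on $\Gamma$ only through $\Gamma_k$, so the
asserted inequality holds with $Y = \log Z$. It remains to show that $\E Z \leq 2$.

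Fix the number $m$ of sites and their ranks $h_1, \ldots, h_m \in \{k, \ldots, K\}$. Given distinct
sites $v_1, \ldots, v_m$ have these ranks with probability at most $\prod_i 2^{-d(h_i - 1)}$. If
$h_i = j$, let $z_i \neq 0$ be the difference between $v_i$ and the preceding vertex of $\Gamma_j$
(possibly the origin). Let $u_i$ be the unit direction of the side of $\Gamma_{j+1}$ into which $v_i$
is inserted, or a fixed unit vector if $\Gamma_{j+1}$ is empty. Note that $u_i$ depends only on the
sites of rank larger than $j$.

When a side of direction $u$ is replaced by a polygonal line, its length increases by the sum of the
non-negative numbers $|z| - z \cdot u$ over the increments $z$ of that line. Discarding the last
increment of each line, we obtain
$$
\ell_j - \ell_{j+1} \, \geq \, \sum_{i : h_i = j} \big( |z_i| - z_i \cdot u_i \big),
\qquad \ell_j \, \geq \, \sum_{i : h_i = j} |z_i| .
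$$
The term of $Z$ attached to $\Gamma$ is thus at most
$$
\prod_{i=1}^m \exp \big( 1 - \alpha_{h_i} (|z_i| - z_i \cdot u_i) - \beta_{h_i} |z_i| \big).
$$
Sum this product over the positions of the sites, by increasing rank and, within each rank, from the
last site to the first. When the turn of $v_i$ comes, it appears in no remaining factor other than
the $i$-th, and $u_i$ does not depend on it. Hence \eqref{eq.sum} applies at each step. Summing next
over the ranks and over $m$,
$$
\E Z \, \leq \, \sum_{m \geq 0} \bigg( \eu \, 2^d C_1
\sum_{j=k}^K 2^{-dj} \alpha_j^{-(d-1)/2} \beta_j^{-(d+1)/2} \bigg)^m \, \leq \, 2
$$
for $c_0 = (2^{d+1} \eu \, C_1)^{-1}$.
\end{proof}

We deduce the upper bound along the geometric sequence $2^K$.

\begin{lemma} \label{lem.upper}
For every $K \geq 1$, there is a random variable $\varepsilon_K \geq 0$ such that
$$
N(2^K) \, \leq \, 2^K (C A_K + \varepsilon_K), \qquad
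\E \, \varepsilon_K \, \leq \, C (A_K + 2^{-K} m_{2^K}),
$$
and such that, for $1 \leq p < d$ and $\kappa = \min (1, \frac dp - 1)$,
\begin{equation} \label{eq.error}
{\| \varepsilon_K \|}_p \, \leq \, C \sum_{k \geq 1} 2^{-\kappa |K-k|} a_k .
\end{equation}
\end{lemma}

\begin{proof}
Write $A = A_K$, and let $R_K$ be the sum of the weights larger than $t_K$ in the box
$[-2^K, 2^K]^d$. If $A = 0$, then $t_K = 0$ and $N(2^K) \leq R_K$, and we take $Y_k = 0$ below. Assume
therefore that $A > 0$.

Consider an animal of $2^K$ sites containing the origin. List its non-zero sites in the order in
which a depth-first traversal of a spanning tree meets them. This defines a tour with
$\ell_1 \leq 2^{K+1}$. A site of rank $k$ has weight at most $t_k$, unless its weight exceeds $t_K$.
Taking the origin into account, the weight of the animal is at most
\begin{equation} \label{eq.weight}
\sum_{k=1}^K t_k n_k + t_K + R_K .
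\end{equation}

For $1 \leq k \leq j \leq K$, set
$$
s_j \, = \, A + \sum_{i=1}^j 2^{2(j-i)/3} \, t_i, \qquad
\alpha_j \, = \, \frac{A}{s_j}, \qquad
\beta_{j,k} \, = \, B \, 2^{2(j-k)/3} \, 2^{-qj} \alpha_j^{1-q} .
$$
With $\beta_j = \beta_{j,k}$, the $j$-th term of \eqref{eq.condition} equals
$B^{-(d+1)/2} \, 2^{-(j-k)(d+1)/3}$. So \eqref{eq.condition} holds for every $k$ if $B = B(d)$ is large
enough. Let $Y_k$ be the variable given by Lemma~\ref{lem.tail}. Multiply the inequality of that lemma
by $t_k$, sum over $k$ and exchange the sums. By the definition of $s_j$,
\begin{align*}
\sum_{k=1}^K t_k n_k
& \, \leq \, \sum_{j=1}^K s_j \alpha_j (\ell_j - \ell_{j+1})
  + B \ell_1 \sum_{j=1}^K s_j 2^{-qj} \alpha_j^{1-q} + \sum_{k=1}^K t_k Y_k \\
& \, = \, A \ell_1 + B \ell_1 A^{1-q} \sum_{j=1}^K (2^{-j} s_j)^q + \sum_{k=1}^K t_k Y_k .
\end{align*}
Since $2^{-j} s_j = 2^{-j} A + \sum_{i \leq j} 2^{-(j-i)/3} a_i$, Young's convolution inequality gives
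$\sum_{j \leq K} (2^{-j} s_j)^q \leq C A^q$. Moreover $t_K \leq 2^K A$. In view of \eqref{eq.weight},
the first assertion holds with
$$
\varepsilon_K \, = \, 2^{-K} \bigg( \sum_{k=1}^K t_k Y_k + R_K \bigg).
$$

As ${\|Y_k\|}_d \leq C$, the first part of $\varepsilon_K$ has $L^p$-norm at most
$C \sum_{k \leq K} 2^{k-K} a_k \leq C A$. Next,
$$
\E R_K \, \leq \, C \, 2^{dK} \bigg( t_K \PP(X>t_K) + \int_{t_K}^\infty \PP(X>t) \, dt \bigg)
\, \leq \, C m_{2^K}
$$
by \eqref{eq.quantile} and \eqref{eq.max}, which gives the bound on $\E \, \varepsilon_K$. Finally,
$R_K \leq \sum_{k>K} t_k S_k$ almost surely, where $S_k$ counts the sites of the box with
$X_v > t_{k-1}$. The variable $S_k$ is binomial with mean at most $C 2^{-d(k-K)}$, so that
$\E S_k^p \leq \E S_k^d \leq C 2^{-d(k-K)}$. Therefore
$$
2^{-K} {\|R_K\|}_p \, \leq \, C \sum_{k>K} 2^{-(k-K)(\frac dp - 1)} a_k ,
$$
and \eqref{eq.error} follows.
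\end{proof}

For the lower bound, the weights $t_k$ will be sought in tubes of length $r_k$ and width $w_k r_k$,
where
\begin{equation} \label{eq.scale}
r_k \, = \, 2^k w_k^{-(d-1)/d}, \qquad \text{so that} \qquad r_k (w_k r_k)^{d-1} \, = \, 2^{dk}.
\end{equation}
The next lemma allows us to assume that these lengths are geometrically separated.

\begin{lemma} \label{lem.select}
Let $w_k \in (0,1]$ be given for $k$ in a finite set $\mathcal J$ of integers, and define $r_k$ by
\eqref{eq.scale}. There is $\mathcal K \subset \mathcal J$ such that the $r_k$, $k \in \mathcal K$,
differ pairwise by a factor at least $8$, and
$\sum_{k \in \mathcal K} w_k^2 \geq \frac{1}{88} \sum_{k \in \mathcal J} w_k^2$.
\end{lemma}

\begin{proof}
Group the indices according to the value of $\lfloor \log_2 r_k \rfloor$. If $k^*$ is the largest index
in the group of $k$, then
$$
w_k^2 / w_{k^*}^2 \, = \, \big( 2^{k-k^*} r_{k^*} / r_k \big)^{2d/(d-1)} \, \leq \, 16 \cdot 4^{k-k^*}.
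$$
The index $k^*$ thus carries at least $\frac{1}{22}$ of the sum over its group. Keep these indices
only, and among them the best residue class of $\lfloor \log_2 r_k \rfloor$ modulo $4$.
\end{proof}

\begin{lemma} \label{lem.lower}
If $K \geq 1$ and $n \geq 36 d \, 2^K$, then $\E H(n) \geq c \, n A_K$.
\end{lemma}

\begin{proof}
We may assume that $A = A_K > 0$. Set $w_k = (a_k/A)^{q/2}$ for $1 \leq k \leq K$, so that
$\sum_k w_k^2 = 1$. Discard the indices with $w_k < 2^{-dk}$, which contribute at most $\frac{1}{15}$
to this sum. Discard also those with $r_k > 2^{K+2}$. They satisfy $w_k < 2^{k-K-2}$ and contribute at
most $\frac{1}{12}$. Let $\mathcal K$ be obtained from the remaining indices by Lemma~\ref{lem.select}.
Then $\sum_{k \in \mathcal K} w_k^2 \geq c$ and, for $k \in \mathcal K$,
\begin{equation} \label{eq.good}
r_k \, \leq \, 2^{K+2}, \qquad w_k r_k \, = \, 2^k w_k^{1/d} \, \geq \, 1, \qquad t_k / r_k \, = \, A w_k^2 .
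\end{equation}

Let $\eta_k(v)$, $k \in \mathcal K$, $v \in \Z^d$, be independent Bernoulli variables of parameters
$2^{-dk}/2$. If $k_0$ is the smallest $k \in \mathcal K$ with $t_k > t$, then by \eqref{eq.quantile}
$$
\PP \Big( \max_{k \in \mathcal K} t_k \eta_k(v) > t \Big) \, \leq \, \frac 12 \sum_{k \geq k_0} 2^{-dk}
\, \leq \, 2^{-dk_0} \, \leq \, \PP(X>t).
$$
By stochastic domination, we may therefore assume that $X_v = \max_{k \in \mathcal K} t_k \eta_k(v)$.

Call $\tau(x) = x_1 + \cdots + x_d$ the time of $x \in \R^d$. We construct piecewise linear curves
$\gamma : [0,dn] \to \R^d$ from $0$ to $(n, \ldots, n)$ with $\tau(\gamma(s)) = s$. The first one is the
straight line, of velocity $u_0 = (\frac 1d, \ldots, \frac 1d)$. There is one stage for each
$k \in \mathcal K$, taken by decreasing order of $r_k$. Put $L = 9d^2$.

At the beginning of stage $k$, every segment of the current curve $\gamma$ lasts at least $L r_k$. For
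the first stage, this follows from \eqref{eq.good} and the assumption on $n$. Cut the segments into
pieces of duration between $L r_k$ and $2 L r_k$. Call a piece active if its velocity is within
Euclidean distance $\frac{1}{2d}$ of $u_0$. The window of a piece is the set of sites $v$ such that
$\tau(v)$ lies in the middle third of its time interval and
$$
\big| v - \gamma(\tau(v)) \big| \, \leq \, d \, w_k r_k .
$$
If the window of an active piece contains a site with $\eta_k(v) = 1$, select one by a fixed rule, and
replace the piece by the two segments joining its endpoints to $v$. All the resulting segments last at
least $L r_k/3$, as required for the next stage.

Stage $k$ changes the velocity by at most $3d w_k / L = w_k/(3d)$, and only on active pieces. The
velocity thus always stays within distance $\frac 1d$ of $u_0$, and has non-negative coordinates. A
selected site remains a vertex of all later curves, so the selected sites have distinct times in
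$(0,dn)$. They are ordered coordinatewise along the final curve, and hence lie on a single directed
lattice path from $0$ to $(n, \ldots, n)$. Consequently,
\begin{equation} \label{eq.collect}
H(n) \, \geq \, \sum_{k \in \mathcal K} t_k \cdot \# \{ \text{sites selected at stage } k \}.
\end{equation}

The change of velocity at a given stage has mean zero on each piece, while all earlier velocities are
constant on that piece. These changes are therefore orthogonal in $L^2([0,dn])$, and at every stage
$$
\frac{1}{dn} \int_0^{dn} |\gamma'(s) - u_0|^2 \, ds \, \leq \, \sum_{k \in \mathcal K} \frac{w_k^2}{9d^2}
\, \leq \, \frac{1}{9d^2} \, .
$$
By Chebyshev's inequality, the inactive pieces occupy at most $\frac 49$ of the time. So stage $k$ has
at least $dn/(4Lr_k)$ active pieces.

The middle third of a piece contains at least $r_k$ integer times. For each of them, there are at least
$(w_k r_k)^{d-1}$ ways to choose $d-1$ integer coordinates within $w_k r_k \geq 1$ of those of $\gamma$.
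The last coordinate is then determined, and the site obtained belongs to the window. By
\eqref{eq.scale}, each window contains at least $2^{dk}$ sites. Since $\eta_k$ is independent of the
earlier stages, each active piece selects a site with conditional probability at least
$1 - \eu^{-1/2} \geq \frac 13$. It follows from \eqref{eq.collect} and \eqref{eq.good} that
$$
\E H(n) \, \geq \, \frac{dn}{12 L} \sum_{k \in \mathcal K} \frac{t_k}{r_k}
\, = \, \frac{dn}{12 L} \, A \sum_{k \in \mathcal K} w_k^2 \, \geq \, c \, n A . \qedhere
$$
\end{proof}

We can now prove the three theorems on lattice models.

\begin{proof}[Proof of Theorem \ref{thm.linear}]
By \eqref{eq.super} and the strong law of large numbers, $\liminf_n H(n)/n \geq \E H(r)/r$ almost
surely, for every $r$. Take $r = 36 d \, 2^K$ and let $K \to \infty$. Lemma~\ref{lem.lower},
\eqref{eq.norm} and \eqref{eq.order} then show that, almost surely,
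$$
\liminf_{n \to \infty} \frac{F(n)}{n} \, \geq \, c \, {\|X\|}_* .
$$
This settles the case ${\|X\|}_* = \infty$, and gives the lower bound on $f$ in the other case.

Assume that ${\|X\|}_* < \infty$. By monotonicity of $N$ on the blocks $[2^{K-1}, 2^K]$ and by
Lemma~\ref{lem.upper},
$$
\sup_{n \geq 1} \frac{N(n)}{n} \, \leq \, C {\|X\|}_* + 2 \bigg( \sum_{K \geq 1} \varepsilon_K^q \bigg)^{1/q}.
$$
By \eqref{eq.error} with $p = q$ and Young's inequality,
$\sum_K \E \, \varepsilon_K^q \leq C \sum_k a_k^q$. This proves \eqref{eq.maximal} for $N$, and hence
for $M$ and $H$ by \eqref{eq.order}.

For $y > 0$, let $F_y$ be built on the weights $\min(X_v, y)$, and $N^y$ on the weights $(X_v - y)^+$.
The ratio $F_y(n)/n$ converges almost surely to a constant $f_y$, by \cite{GK94} for $M$ and $N$ and by
Kingman's theorem for $H$. Furthermore, $0 \leq F(n) - F_y(n) \leq N^y(dn+1)$. So the upper and lower
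limits of $F(n)/n$ are both within $(d+1) \sup_n N^y(n)/n$ of $f_y$. By \eqref{eq.maximal}, this
quantity tends to $0$ in $L^q$ as $y \to \infty$, because
$$
{\| (X-y)^+ \|}_*^q \, \leq \, \int_y^\infty t^{q-1} \, \PP(X>t)^{q/d} \, dt .
$$
Thus $F(n)/n$ converges almost surely to the constant $f = \lim_{y \to \infty} f_y$. Convergence in
$L^q$ and the bound $f \leq C {\|X\|}_*$ follow from \eqref{eq.maximal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.mean}]
The function $\Psi(n) = n \Lambda_n + m_n$ is non-decreasing. We have $m_{2n} \leq 2^d m_n$, and
$2^K (A_{K+1} - A_K) \leq t_{K+1} \leq C m_{2^K}$ by \eqref{eq.max}. Hence $\Psi(2n) \leq C \Psi(n)$.

Lemma~\ref{lem.upper} gives $\E N(2^K) \leq C \Psi(2^K)$, and therefore $\E N(n) \leq C \Psi(n)$ for
all $n$. In the other direction, $\E H(n) \geq m_n$, since every site of $\{1, \ldots, n\}^d$ lies on a
directed path from $0$ to $(n, \ldots, n)$. If $n \geq 72 d$, let $K$ be the largest integer with
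$36 d \, 2^K \leq n$. Then Lemma~\ref{lem.lower} yields
$\E H(n) \geq c \Psi(2^K) \geq c \Psi(n)$. For $n < 72 d$, the three expectations are at least
$\E X = \Psi(1) \geq c \Psi(n)$. The conclusion follows from \eqref{eq.order} and the doubling property
of $\Psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.as}]
By \eqref{eq.quantile} and \eqref{eq.norm}, the assumptions imply that $a^* = \sup_k a_k < \infty$ and
$A_K \to \infty$. As $A_{K+1} \leq A_K + a^*$, we have $A_{K+1}/A_K \to 1$. In view of
\eqref{eq.order}, it suffices to prove the upper bound for $N$ and the lower bound for $H$.

For the upper bound, fix $p \in (q,d)$. When $A_K \geq a^*$, we have $A_k \leq (1 + |K-k|) A_K$ for all
$k$. By \eqref{eq.error}, with the convention $0/0 = 0$,
$$
\Big\| \frac{\varepsilon_K}{A_K} \Big\|_p \, \leq \,
C \sum_{k \geq 1} \big( 1 + |K-k| \big) \, 2^{-\kappa |K-k|} \, \frac{a_k}{A_k} \, .
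$$
On the other hand,
$$
\sum_k \Big( \frac{a_k}{A_k} \Big)^p \, \leq \, (a^*)^{p-q} \sum_k \frac{A_k^q - A_{k-1}^q}{A_k^p} \, < \, \infty
$$
by comparison with $\int^\infty x^{-p/q} dx$. By Young's inequality, $\E (\varepsilon_K/A_K)^p$ is
summable over large $K$. Hence $\varepsilon_K / A_K \to 0$ almost surely, and Lemma~\ref{lem.upper}
together with the monotonicity of $N$ gives the claim.

For the lower bound, let $K_i$ be the first $K$ such that $A_K \geq 2^i$. For large $i$, we have
$A_{K_i} \leq 2^{i+1}$ and $K_{i+1} - K_i \geq i$. Put $\rho_i = 36 d \, 2^{K_i}$. By
Lemmas~\ref{lem.lower} and \ref{lem.upper}, for large $i$,
$$
\E H(\rho_i) \, \geq \, c \, \rho_i 2^i, \qquad {\| H(\rho_i) \|}_q \, \leq \, C \rho_i 2^i .
$$
By the Paley--Zygmund inequality, there is $c_1 = c_1(d) > 0$ such that each block $H_j(\rho_i)$ in
\eqref{eq.super} exceeds $c_1 \rho_i 2^i$ with probability at least $c_1$. Call such a block successful.

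Let $\nu_i = \lfloor 2^{K_{i+1}} / \rho_i \rfloor \geq 2^i/(36d) - 1$. By Chernoff's bound, the
probability that, for some $m \geq \nu_i$, fewer than $c_1 m/2$ of the first $m$ blocks are successful
is at most $C \eu^{-c \nu_i}$. This is summable in $i$. By the Borel--Cantelli lemma and
\eqref{eq.super}, almost surely for all large $i$,
$$
H(n) \, \geq \, c \, n \, 2^i \qquad \text{for every } n \geq 2^{K_{i+1}} .
$$
Since $\Lambda_n \leq 2^{i+3}$ for $n \leq 2^{K_{i+2}}$, the proof is complete.
\end{proof}

It remains to treat the Boolean model. The first part of the proof is a multiplicative version of
Lemma~\ref{lem.lower}. The last part follows the strategy of \cite{GT17}, in which large balls are
controlled by greedy paths, with Theorem~\ref{thm.linear} as the new input.

\begin{proof}[Proof of Theorem \ref{thm.boolean}]
Assume first that ${\|R\|}_* = \infty$. We show that $\mu = 0$. In this part, constants may depend on
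$\lambda$. Define $t_k$ and $a_k$ from $R$. Represent each radius as
$\inf \{ t \geq 0 \, ; \, \PP(R>t) \leq U \}$, with $U$ uniform on $(0,1)$. The centres for which
$2^{-d(k+1)} < U \leq 2^{-dk}$ form independent Poisson processes $\chi_k$ of intensities at least
$\lambda 2^{-dk}/2$, and the corresponding radii are at least $t_k$.

Set $w_k = \min(a_k^{q/2}, \frac 13)$, so that $\sum_k w_k^2 = \infty$ by \eqref{eq.norm}. By
Lemma~\ref{lem.select}, there are finite sets $\mathcal K$ with $\sum_{k \in \mathcal K} w_k^2$
arbitrarily large and on which the $r_k$ of \eqref{eq.scale} differ pairwise by a factor at least $8$.
Fix such a set, and note that
$$
b_k \, = \, w_k^2 r_k \, = \, 2^k w_k^{2/q} \, \leq \, \min (t_k, r_k/9).
$$

Let $|x| \geq \max_{k \in \mathcal K} r_k$. We modify the segment $[0,x]$ in stages, by decreasing order
of $r_k$. At each stage, the path consists of free segments, which lie in $\Sigma$, and of charged
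segments. Initially the whole segment is charged. At stage $k$, the charged segments have length at least
$r_k$, and we cut them into pieces of length between $r_k$ and $2r_k$. Around the middle third of a
piece, consider the cylinder of radius $h = w_k r_k/2$. By \eqref{eq.scale}, its volume is at least
$c \, 2^{dk}$. So, given the earlier stages, it contains a point of $\chi_k$ with probability at least $c$.

If it does, replace the piece by the two segments joining its endpoints to one such point. The length
increases by at most $3h^2/r_k \leq b_k$. Declare free the part of length $b_k$ of each of the two
segments next to the point. These parts lie in $\Sigma$ since $b_k \leq t_k$. The charged length has
then decreased by at least $b_k$. The two remaining charged segments have length at least
$r_k/3 - r_k/9 \geq r_k/8$, as required for the next stage.

Stage $k$ therefore multiplies the expected charged length by at most $1 - c w_k^2$. Hence
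$$
\E \, T(0,x) \, \leq \, |x| \prod_{k \in \mathcal K} (1 - c w_k^2).
$$
Letting $|x| \to \infty$ and then varying $\mathcal K$ gives $\mu = 0$.

\medskip

Assume next that $\mu > 0$. The function $T$ is $1$-Lipschitz in each variable. Using finite nets on the
two spheres, we see that, with probability tending to $1$, $T(x,y) \geq \mu r/2$ for all $|x| = r$ and
$|y| = 2r$. Thus $\pi(r) \to 0$.

\medskip

Assume finally that ${\|R\|}_* < \infty$ and $\pi(r) \to 0$. We show that $\mu > 0$. Constants again
depend only on $d$. Let $\varepsilon = \varepsilon(d) > 0$ be specified below, let $\rho$ be large, and
set $s = \rho \sqrt d$. Call a ball large if its radius exceeds $\rho$, and let $\Sigma^-$ be the union
of the other balls. For $v \in \Z^d$, let $Q_v = \rho (v + [0,1]^d)$. Let $\rho X_v$ be the greatest
radius of a large ball centred in $Q_v$, with $X_v = 0$ if there is none. The $X_v$ are independent,
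with a common law satisfying $\PP(X>t) \leq \lambda \rho^d \, \PP ( R > \rho \max(t,1) )$. Therefore
$$
{\|X\|}_*^q \, \leq \, C \lambda^{q/d} \int_{\rho/2}^\infty r^{q-1} \, \PP(R>r)^{q/d} \, dr ,
$$
which tends to $0$ as $\rho \to \infty$.

Given $\delta > 0$, call $v$ bad if some polygonal path joining the spheres of radii $s$ and $2s$ around
$\rho v$ has length at most $\delta$ outside $\Sigma^-$. Only finitely many balls of $\Sigma^-$ meet this
annulus. If they do not connect the two spheres, the lengths outside $\Sigma^-$ of the crossing paths
are bounded away from zero. Hence $\PP(v \text{ is bad}) \leq \pi(s) + 1/\rho$ for a small enough
$\delta = \delta(\rho) > 0$.

Whether $v$ is bad depends only on the balls centred within distance $3s$ of $\rho v$. So $\Z^d$ splits
into $C$ classes, on each of which the indicators of the bad sites are independent. Apply
Theorem~\ref{thm.linear} to the $X_v$, and to the indicators of each class, completed by independent
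copies outside the class. We find that $\rho$ and $\delta$ can be fixed so that the following holds almost
surely, for all large $m$:
\begin{equation} \label{eq.sparse}
\begin{array}{c}
\text{every animal of $m$ sites containing the origin has weight at most $\varepsilon m$} \\
\text{and contains at most $\varepsilon m$ bad sites.}
\end{array}
\end{equation}

Call $v$ covered if a large ball meets the closed ball of radius $2s$ around $\rho v$. A covered site
belongs to a set
$$
D_u \, = \, \big\{ v \in \Z^d \, ; \, |v - u| \leq 4 \sqrt d \, X_u \big\} \qquad \text{with } X_u > 1 .
$$
Consider a polygonal path from $0$ to $x$, where $|x| > 4s$, and let $\xi$ be the set of sites $v$ such
that the path meets $Q_v$. If $v \in \xi$ is neither bad nor covered, the path crosses the annulus around
$\rho v$ and spends a time at least $\delta$ there. These annuli have bounded overlap. The travel time is
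thus at least $c \, \delta g$ whenever $\xi$ contains $g$ sites which are neither bad nor covered.

The set $\xi$ is connected by steps of length at most $\sqrt d$. It contains $0$ and a site $z$ with
$|z| \geq |x|/\rho - \sqrt d$. Cover it by the singletons of its uncovered sites and by sets $D_u$.
From this cover, extract a chain of distinct sets, the first containing $0$ and the last containing
$z$, in which consecutive sets are at distance at most $\sqrt d$. Let $b$ and $g$ be the numbers of its
bad and of its other singletons, and let $W$ be the sum of $X_u$ over its sets $D_u$.

Join the origin, the successive centres of these sets and $z$ by shortest lattice paths. This produces an
animal whose number $m$ of sites satisfies
$$
|z| \, \leq \, m \, \leq \, C_2 (g + b + W),
$$
where $C_2 = C_2(d)$. If $|x|$ is large, \eqref{eq.sparse} gives $b + W \leq 2 \varepsilon m$. Choosing
$\varepsilon = 1/(4C_2)$, we get $g \geq |z|/(2C_2)$. This holds for every path from $0$ to $x$, so that
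$\mu \geq c \, \delta / \rho > 0$. Theorem~\ref{thm.boolean} is proved.
\end{proof}

\end{document}
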